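\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\Th}{\Theta^{\mathrm{top}}_{\Q}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\sign}{\operatorname{sign}}

\begin{document}

\title[Extending characters over rational homology balls]{Extending Characters over\\ Topological Rational Homology Balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a rational homology $3$-sphere. We show that the Witt class of its linking form does not determine whether $M$ bounds a topological rational homology ball. The kernel of the linking form homomorphism on the topological rational homology cobordism group has a direct summand $\Z^\infty\oplus(\Z/2)^\infty$, and a manifold whose linking form has order four has infinite order. The main tool is an extension theorem: a character of prime power order that extends over the ball has an extension with vanishing relative first homology. The Casson--Gordon ribbon inequality therefore holds for these characters on every rational homology ball.
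\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction}

\section{The bounding question}

This paper answers the following question: \emph{if a rational homology $3$-sphere has metabolic linking form, must it bound a topological rational homology $4$-ball?}

Let $\Th$ be the group of oriented rational homology $3$-spheres, under connected sum, modulo topological rational homology cobordism. Let $W(\Q/\Z)$ be the Witt group of linking forms on finite abelian groups. The linking form defines a homomorphism
\[
\lk\colon\Th\longrightarrow W(\Q/\Z),
\]
which is onto by \cite{KK}. The question then reads as follows; see \cite{KL} and the problem list \cite{K3}.

\begin{question}\label{q:main}
Is $\lk$ injective?
\end{question}

The answer is no, and the kernel is large.

\begin{theorem}\label{thm:main}
The kernel of $\lk$ contains a subgroup isomorphic to $\Z^\infty\oplus(\Z/2)^\infty$ that is a direct summand of $\Th$. The lens spaces $L(n^2,1)$, $n\ge3$, form a basis of its free part.
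\end{theorem}

The group $W(\Q/\Z)$ has a summand $\Z/4$ for every prime $p\equiv3\pmod4$. None of this $4$-torsion lifts to torsion in $\Th$.

\begin{theorem}\label{thm:factor}
The homomorphism $\lk$ factors through a direct sum of copies of $\Z$ and $\Z/2$. In particular, a rational homology sphere whose linking form has order four in $W(\Q/\Z)$ has infinite order in $\Th$.
\end{theorem}

In Part~I we prove the extension theorem on which both results rest. It concerns arbitrary finite complexes. In Part~II we apply it to $4$-manifolds. Its first consequence involves the Casson--Gordon signature $\sigma(M,\chi)$ and the nullity $\eta(M,\chi)=\dim H_1(M;\C_\chi)$ of a character $\chi$.

\begin{theorem}\label{thm:ball}
Let $W$ be a topological rational homology $4$-ball with boundary $M$, and let $p$ be a prime. Let $P$ be the group of characters of $H_1(M)$ of $p$-power order that extend over $W$. Then every $\chi\in P$ satisfies
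\[
|\sigma(M,\chi)|\le 1+\eta(M,\chi).
\]
Moreover, $P$ is generated by characters with $|\sigma(M,\chi)|+\eta(M,\chi)=1$.
\end{theorem}

For example, the characters of order $3$ on $L(9,1)$ would extend over any rational homology ball, and they have $|\sigma|=3$ and $\eta=0$. So $L(9,1)$ bounds no such ball, which already answers Question~\ref{q:main}.

\subsection{Motivation and earlier work}

Freedman proved that every integral homology $3$-sphere bounds a contractible topological manifold \cite{Fr}. Question~\ref{q:main} asks for the rational analogue. The smooth analogue is false, and Lisca determined which sums of lens spaces bound smooth rational balls \cite{Li}. His proof uses Donaldson's theorem and does not apply to topological manifolds.

Signatures of covers do apply to topological manifolds. The argument of Casson and Gordon for ribbon knots \cite{CG78,CG86} gives the inequality of Theorem~\ref{thm:ball} when $\pi_1(M)\to\pi_1(W)$ is onto. For characters of $p$-power order, it is enough that $H_1(W,M;\Z/p)=0$; compare \cite{Gi81,GL}. For a general rational ball, the estimate acquires an error term that grows with the rank of $H_1(W,M;\Z/p)$, and the boundary places no bound on this rank. Theorem~\ref{thm:ball} removes the error term. We know of no earlier obstruction, other than the linking form, to bounding an arbitrary topological rational ball.

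Our approach has parallels with the work of Kjuchukova and Orr on dihedral quotients of knot groups \cite{KO}. They prescribe a representation on the boundary, leave the extension free, and cone off the meridian to form a space $KG=BG\cup B^2$. Their obstruction turns out to be a self-linking number. We use the same number and a similar cone. The self-linking number detects characters that are forced to pass from one end of a cobordism to another. Coning off the subspace where a character is prescribed gives a space whose characters parametrize the possible extensions. In \cite{KO} the coned-off space is simply connected. Here it has finite first homology, and a determinant over that group shows that some extension creates no new twisted homology. No theorem of \cite{KO} is assumed in the proofs.

Several other ingredients have precedents.
\begin{itemize}
\item The determinant identity in Lemma~\ref{lem:det} is the one in the standard group-theoretic proof of Furtw\"angler's principal ideal theorem \cite[Chapter VI, \S7]{Ne}.
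\item Reduction modulo $1-\zeta$ is the usual way of handling characters of prime power order, as in \cite{CG86}.
\item Gilmer studied Witt groups of forms decorated by Casson--Gordon invariants \cite{Gi83}.
\item The maximal choice in Section~\ref{sec:psi} imitates connected Heegaard Floer homology \cite{HHL}.
\item Theorem~\ref{thm:factor} is in the spirit of Livingston and Naik's obstruction to $4$-torsion in knot concordance \cite{LN}.
\end{itemize}

\begin{remark}
Kim and Livingston \cite{KL} conjectured that, topologically, every rational homology sphere is cobordant to a sum of manifolds whose first homology groups have prime power order. Injectivity of $\lk$ would have implied this. Our invariants treat one prime at a time, and they do not decide that weaker conjecture. We also do not compute $\Th$.
\end{remark}

\subsection{Plan of the paper and further results}

Section~\ref{sec:cone} introduces the coned-off space and its determinant, and Section~\ref{sec:ext} proves the Extension Theorem~\ref{thm:ext}. Section~\ref{sec:machinery} applies it to $4$-manifolds and proves Theorem~\ref{thm:ball}. Section~\ref{sec:criteria} contains the Matching Theorem~\ref{thm:match}, which says that in any rational homology cobordism the linking forms of the ends cancel in pairs of pieces. From it we build the homomorphism of Theorem~\ref{thm:factor}. Section~\ref{sec:apps} proves Theorem~\ref{thm:main}. It also determines all relations in $\Th$ among lens spaces of prime order (Theorem~\ref{thm:prime}).

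\part*{Part I. General extension theory}

\section{Characters and the coned-off space}\label{sec:cone}

In this section we fix notation and attach a determinant to a map $Z\to Y$. In Part~I, spaces are connected and have the homotopy type of finite complexes. Compact connected topological manifolds have this property \cite{We}.

\subsection{Characters}

Fix a prime $p$ and put
\[
V(Y)=\operatorname{Hom}\bigl(H_1(Y),\Z[1/p]/\Z\bigr).
\]
From now on, a \emph{character} is an element of $V(Y)$. Characters are written additively and have $p$-power order. Put $e(x)=\exp(2\pi ix)$. We write $H_*(Y;\chi)$ for homology with coefficients in the rank one complex local system with holonomy $e\circ\chi$. Note that $H_0(Y;\chi)=0$ exactly when $\chi\ne0$.

\begin{definition}
A character $\chi$ is \emph{regular} if $\chi\ne0$ and $H_1(Y;\chi)=0$.
\end{definition}

\begin{example}\label{ex:regular}
Every nonzero character of a circle is regular. So is every nonzero character of a space with finite fundamental group, such as a lens space.
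\end{example}

\subsection{The determinant of a pair}\label{sec:det}

Let $Z\to Y$ be a map, which we may take to be an inclusion of finite complexes. Form $K=Y\cup CZ$ by attaching the cone on $Z$. Then
\[
H_1(K)=H_1(Y,Z)=\operatorname{coker}\bigl(H_1(Z)\to H_1(Y)\bigr).
\]
So the characters of $Y$ with a given restriction to $Z$, if there are any, form a coset of $V(K)$.

Assume that $H_1(K)$ is finite, of order $N$. Let $B$ be its largest quotient of $p$-power order. Then $V(K)$ is the dual group of $B$, and $N/|B|$ is prime to $p$.

After collapsing a maximal tree, we may assume that $Y$ has one vertex and that it lies in $Z$. Put $H=H_1(Y)$. The cellular chain complex of $(Y,Z)$ over $\Z[H]$ ends in
\[
C_2\xrightarrow{\ \partial\ }C_1=\Z[H]^m\longrightarrow0 .
\]
Over $\Z$, the image of $\partial$ is a sublattice of $\Z^m$ of index $N$. Choose $m$ elements of $C_2$ whose boundaries map to a basis of this sublattice. Let $A$ be the $m\times m$ matrix formed by these boundaries, and put
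\[
\delta=\det A\in\Z[H].
\]
We write $\delta(\chi)\in\C$ for the image of $\delta$ under $h\mapsto e(\chi(h))$.

\begin{lemma}\label{lem:det}
\begin{enumerate}
\item If $\delta(\chi)\ne0$, then $H_1(Y,Z;\chi)=0$.
\item The image of $\delta$ in $\Z[B]$ is $\pm\dfrac{N}{|B|}\displaystyle\sum_{b\in B}b$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\delta(\chi)\ne0$, then $\partial$ is onto with coefficients twisted by $\chi$. This proves (1).

Let $\psi\in V(K)$ be nonzero. As a character of $Y$ it is nonzero and vanishes on $Z$. Hence $H_0(Y;\psi)=0$ and $H_0(Z;\psi)=\C$, so the exact sequence of the pair gives $H_1(Y,Z;\psi)\ne0$. By (1), $\delta(\psi)=0$. At the zero character, $\delta(0)=\pm N$. An element of $\C[B]$ is determined by its values at the characters of $B$, and the element in (2) has exactly these values.
\end{proof}

\section{Regular characters and the general extension theorem}\label{sec:ext}

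We now show that one of the extensions of a character is always well behaved. We then deduce that regular characters are plentiful.

\subsection{The Extension Theorem}

\begin{theorem}[The Extension Theorem]\label{thm:ext}
Suppose that $H_1(Y,Z)$ is finite. For every $\chi_0\in V(Y)$ there is a character $\chi\in V(Y)$ with
\[
\chi|_Z=\chi_0|_Z\qquad\text{and}\qquad H_1(Y,Z;\chi)=0 .
\]
\end{theorem}

\begin{proof}
Choose a root of unity $\zeta\ne1$ of $p$-power order such that $e\circ\chi_0$ takes values in $R=\Z[\zeta]$. Write $\delta=\sum_h n_hh$, let $\bar h$ be the image of $h$ in $B$, and put
\[
\delta_0=\sum_{h\in H}n_h\,e(\chi_0(h))\,\bar h\ \in R[B].
\]
The ring homomorphism $R\to\Z/p$ with $\zeta\mapsto1$ carries $\delta_0$ to the image of $\delta$ in $(\Z/p)[B]$. By Lemma~\ref{lem:det}(2), that image is a nonzero multiple of $\sum_b b$. Hence $\delta_0\ne0$.

It follows that $\delta_0$ has nonzero value at some character $\psi$ of $B$. That value is $\delta(\chi_0+\psi)$. Put $\chi=\chi_0+\psi$ and apply Lemma~\ref{lem:det}(1).
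\end{proof}

\begin{example}
The choice of extension matters. Let $Y$ be the Klein bottle, with group $\langle u,t\mid utu^{-1}t\rangle$, let $Z$ be the loop $u$, and let $p=2$. Here $\delta=u+t$. The character $u\mapsto\frac12$ of $Z$ has two extensions. The one with $t\mapsto0$ has $H_1(Y,Z;\chi)=\C$. The one with $t\mapsto\frac12$ has $H_1(Y,Z;\chi)=0$.
\end{example}

\begin{remark}
Prime power order is necessary. Let $Y$ be the trefoil exterior and $Z$ a meridian. A homomorphism $H_1(Z)\to\Q/\Z$ of order $6$ has only one extension, and its twisted first homology is nonzero.
\end{remark}

\subsection{Consequences}

\begin{corollary}\label{cor:regular}
Suppose that $H_1(Y)$ is finite.
\begin{enumerate}
\item If a regular character of $Z$ extends over $Y$, then it has a regular extension.
\item The regular characters of $Y$ generate $V(Y)$.
\end{enumerate}
\end{corollary}

\begin{proof}
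For (1), apply Theorem~\ref{thm:ext} and the exact sequence
\[
H_1(Z;\chi)\to H_1(Y;\chi)\to H_1(Y,Z;\chi).
\]

Suppose that (2) fails. Then some nonzero $g\in H_1(Y)$ of $p$-power order is killed by every regular character. Represent $g$ by a map $Z=S^1\to Y$, and choose $\chi_0$ with $\chi_0(g)\ne0$. The restriction of $\chi_0$ to $Z$ is regular. By (1), some regular character of $Y$ is nonzero on $g$, a contradiction.
\end{proof}

\part*{Part II. The case of rational homology spheres}

We now apply Part~I to a $4$-manifold and its boundary components. Manifolds are compact, oriented and topological. The letters $M$ and $N$, with or without subscripts, denote rational homology $3$-spheres.

\section{Four-dimensional machinery}\label{sec:machinery}

This section recalls the standard facts that we need and then computes the twisted homology of a regular character.

\subsection{Fillings}

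\begin{definition}
A \emph{filling} of $M_1,\dots,M_n$, where $n\ge1$, is a connected $4$-manifold $W$ with $\partial W=M_1\sqcup\dots\sqcup M_n$ and $H_1(W;\Q)=H_2(W;\Q)=0$.
\end{definition}

A filling has signature zero and Euler characteristic $2-n$. A filling of $M$ is a rational homology ball. A filling of $M,-M'$ is a rational homology cobordism from $M$ to $M'$, which we call simply a \emph{cobordism}. We use three standard constructions.

\begin{enumerate}
\item[(F1)] Gluing two fillings along one boundary component of each gives a filling, provided some boundary remains. A character of the union is a pair of characters that agree on the common component.
\item[(F2)] Attaching a $1$-handle to $(M_1\sqcup M_2)\times[0,1]$ gives a filling of $M_1$, $M_2$ and $-(M_1\#M_2)$.
\item[(F3)] Let $n\ge2$. Delete from $W$ tubular neighborhoods of disjoint arcs joining $M_2$ to each of $M_3,\dots,M_n$. The result is a filling of $M_1$ and $M_2\#\cdots\#M_n$ with the same fundamental group. Such neighborhoods exist because $W$ is smoothable away from a point \cite[\S8.2]{FQ}.
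\end{enumerate}

\subsection{The self-linking obstruction}

The linking form identifies $V(M)$ with the $p$-primary part of $H_1(M)$. Transporting the form gives a nonsingular symmetric pairing $\lambda\colon V(M)\times V(M)\to\Q/\Z$. Put $\theta(\chi)=\lambda(\chi,\chi)$. For the double branched cover of a knot, this is the dihedral obstruction of \cite{KO}.

For a filling $W$ and $\chi\in V(W)$, write $\chi_i=\chi|_{M_i}$. Put
\[
P=\operatorname{im}\Bigl(V(W)\to\bigoplus_iV(M_i)\Bigr),\qquad U_i=P\cap V(M_i).
\]
Thus $U_i$ consists of the characters of $M_i$ that have an extension vanishing on all the other ends. We call $U_i$ the \emph{kernel of $W$ at $M_i$}.

\begin{lemma}\label{lem:lag}
We have $P=P^\perp$. The projection of $P$ to $V(M_i)$ is $U_i^\perp$. In particular, $U_i\subseteq U_i^\perp$, so $\theta$ vanishes on $U_i$.
\end{lemma}

\begin{proof}
Let $Q$ be the kernel of $H_1(\partial W)\to H_1(W)$. The Bockstein and duality give
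\[
H^1(W;\Q/\Z)\cong H^2(W;\Z)\cong H_2(W,\partial W),
\]
and restriction corresponds to the boundary map, whose image is $Q$. So the classes in $H^1(\partial W;\Q/\Z)$ that extend over $W$ are the ones dual to elements of $Q$. Since $\Q/\Z$ is divisible, they are also the ones that vanish on $Q$. Hence $Q=Q^\perp$, and taking $p$-primary parts gives $P=P^\perp$.

An element of $V(M_i)$ is orthogonal to the projection of $P$ exactly when it lies in $P^\perp\cap V(M_i)=U_i$. Taking orthogonal complements gives the second claim.
\end{proof}

\subsection{Signature defects}

Let $\chi$ be a character of a closed $3$-manifold $Y$. Some positive multiple $r(Y,\chi)$ bounds a pair $(X,\chi)$, and the Casson--Gordon signature \cite{CG78} is
\[
\sigma(Y,\chi)=\tfrac1r\bigl(\sign_\chi X-\sign X\bigr).
\]
Here $\sign_\chi X$ is the signature of the hermitian intersection form on $H_2(X;\chi)$. The value does not depend on $X$, and topological $X$ are allowed. Indeed, the rational topological bordism of a finite cyclic group in dimension $4$ is that of a point, so $\sign_\chi=\sign$ on closed manifolds.

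We have $\sigma(Y,0)=0$ and $\sigma(-Y,\chi)=-\sigma(Y,\chi)$. For a filling $W$ and $\chi\in V(W)$,
\begin{equation}\label{eq:sig}
\sum_i\sigma(M_i,\chi_i)=\sign_\chi W .
\end{equation}

\subsection{Regular characters of a filling}

Write $b_j=\dim H_j(W;\chi)$. By duality, $b_j=\dim H_{4-j}(W,\partial W;\chi)$. For $\chi\ne0$ we have $b_0=b_4=0$, and therefore
\begin{equation}\label{eq:euler}
b_2=2-n+b_1+b_3 .
\end{equation}

\begin{proposition}\label{prop:two}
Let $\chi$ be a regular character of a filling $W$. Then at most two of the restrictions $\chi_i$ are nonzero.
\begin{enumerate}
\item If $\chi_i$ is the only nonzero restriction, then
\[
|\sigma(M_i,\chi_i)|+\eta(M_i,\chi_i)=1.
\]
\item If $\chi_i$ and $\chi_j$ are nonzero, with $i\ne j$, then both are regular, and
\[
\sigma(M_j,\chi_j)=-\sigma(M_i,\chi_i).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k$ be the number of nonzero restrictions. Since $H_0(W;\chi)$ and $H_1(W;\chi)$ vanish, $H_1(W,\partial W;\chi)\cong H_0(\partial W;\chi)$. So $b_3=n-k$. By \eqref{eq:euler}, $b_2=2-k$, and hence $k\le2$.

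Consider the exact sequence
\[
H_2(W;\chi)\to H_2(W,\partial W;\chi)\to H_1(\partial W;\chi)\to0 .
\]
Its first two terms have dimension $2-k$, and its first map is the adjoint of the intersection form. Ends with $\chi_l=0$ contribute nothing to $H_1(\partial W;\chi)$.

If $k=1$, the intersection form is defined on a line and has rank $1-\eta(M_i,\chi_i)$. Now \eqref{eq:sig} gives (1). If $k=2$, all terms of the sequence vanish, and \eqref{eq:sig} gives (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
Let $\chi\in P$ be nonzero. By Theorem~\ref{thm:ext} with $Z=M$, it has an extension, also written $\chi$, with $H_1(W,M;\chi)=0$. Then $b_3=0$ and $b_1\le\eta(M,\chi)$. By \eqref{eq:sig} and \eqref{eq:euler},
\[
|\sigma(M,\chi)|\le b_2=1+b_1\le1+\eta(M,\chi).
\]
The last assertion follows from Corollary~\ref{cor:regular}(2) and Proposition~\ref{prop:two}(1).
\end{proof}

We also need a version for cobordisms.

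\begin{lemma}\label{lem:kernel}
Let $U$ be the kernel at $M$ of a cobordism $W$ from $M$ to $N$. Every regular $\chi\in U$ satisfies $|\sigma(M,\chi)|=1$.
\end{lemma}

\begin{proof}
A path from $M$ to $N$ gives a map $Z=M\vee N\to W$. The character $(\chi,0)$ of $Z$ extends over $W$, and it is regular by the Mayer--Vietoris sequence. Corollary~\ref{cor:regular}(1) gives a regular extension, and Proposition~\ref{prop:two}(1) applies to it.
\end{proof}

\section{Cobordism criteria}\label{sec:criteria}

We record the regular characters of a manifold, together with their signatures, as markings on its linking form. The markings split the form canonically into pieces, and a filling matches these pieces in pairs.

\subsection{Marked linking forms}

\begin{definition}
A \emph{marked form} is a triple $X=(V,\lambda,\Sigma)$ consisting of a finite abelian $p$-group $V$, a nonsingular symmetric pairing $\lambda\colon V\times V\to\Q/\Z$, and a finite set $\Sigma\subseteq(V\smallsetminus\{0\})\times\Q$. If $(x,s)\in\Sigma$, we say that $x$ is \emph{marked}, with \emph{mark} $s$. We require the marked elements to generate $V$.
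\end{definition}

Isomorphisms are isometries that preserve $\Sigma$. The negative $-X$ is obtained by changing the signs of $\lambda$ and of all marks.

A \emph{decomposition} of $X$ is an orthogonal decomposition $V=\bigoplus_aV_a$ in which every marked element lies in some $V_a$. Each $V_a$ is then generated by its marked elements, so it is a marked form $X_a$. We write $X=\bigoplus_aX_a$. A nonzero marked form is \emph{indecomposable} if it has no decomposition with two nonzero summands.

\begin{example}
A nonzero marked form on a cyclic $p$-group is indecomposable.
\end{example}

\begin{lemma}\label{lem:unique}
Every marked form has exactly one decomposition into indecomposable summands.
\end{lemma}

\begin{proof}
Existence follows by induction on $|V|$. Suppose that $V=\bigoplus V_a=\bigoplus V'_b$ are two such decompositions. The subgroups $V_a\cap V'_b$ are mutually orthogonal and independent, and every marked element lies in one of them. Since the marked elements generate $V$, these subgroups form a decomposition of $X$. It refines both given decompositions. By indecomposability, its nonzero summands are the $V_a$, and they are also the $V'_b$.
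\end{proof}

Let $\F_p$ be the abelian group generated by the isomorphism classes $[T]$ of indecomposable marked forms, subject to the relations $[T]+[-T]=0$. It is a direct sum, with one copy of $\Z$ for each pair $\{T,-T\}$ with $T\not\cong-T$, and one copy of $\Z/2$ for each $T\cong-T$.

For any marked form $X$, let $[X]\in\F_p$ be the sum of the classes of its indecomposable summands. By Lemma~\ref{lem:unique}, this class is well defined and additive under decompositions, and $[-X]=-[X]$.

\subsection{The Matching Theorem}

Let $U\subseteq V(M)$ be a subgroup with $U\subseteq U^\perp$. Then $\lambda$ induces a nonsingular pairing on $U^\perp/U$. Put
\[
\Sigma(M,U)=\bigl\{(\chi+U,\ \sigma(M,\chi)) : \chi\in U^\perp\smallsetminus U\text{ is regular}\bigr\}
\]
and $X(M,U)=\bigl(U^\perp/U,\lambda,\Sigma(M,U)\bigr)$.

\begin{theorem}[The Matching Theorem]\label{thm:match}
Let $W$ be a filling of $M_1,\dots,M_n$, with kernels $U_1,\dots,U_n$. Then each $X(M_i,U_i)$ is a marked form, and there are decompositions
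\[
X(M_i,U_i)=\bigoplus_{j\ne i}X_{ij}\qquad\text{with}\qquad X_{ji}\cong-X_{ij}.
\]
Consequently $\sum_i[X(M_i,U_i)]=0$ in $\F_p$.
\end{theorem}

\begin{proof}
Put $V_i=U_i^\perp/U_i$ and $\bar P=P/\bigoplus_iU_i\subseteq\bigoplus_iV_i$. By Lemma~\ref{lem:lag}, the pairing vanishes on $\bar P$, and $\bar P$ projects onto each $V_i$. By the definition of $U_i$, we have $\bar P\cap V_i=0$.

\emph{Step 1: the pieces.} For $j\ne i$, let $V_{ij}\subseteq V_i$ be the projection of $\bar P\cap(V_i\oplus V_j)$. This intersection meets $V_i$ and $V_j$ trivially, so it is the graph of an isomorphism $\phi_{ij}\colon V_{ij}\to V_{ji}$. Note that $\phi_{ji}=\phi_{ij}^{-1}$.

Because the pairing vanishes on $\bar P$, the map $\phi_{ij}$ changes the sign of $\lambda$. For the same reason, $V_{ij}\perp V_{il}$ when $j\ne l$: the pairing of $(x,\phi_{ij}x)$ with $(x',\phi_{il}x')$ is $\lambda(x,x')$.

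\emph{Step 2: each mark has a partner.} Let $\chi\in U_i^\perp\smallsetminus U_i$ be regular, and put $x=\chi+U_i$. By Lemma~\ref{lem:lag}, $\chi$ extends over $W$. By Corollary~\ref{cor:regular}(1), it has a regular extension $\tilde\chi$.

Since $\chi\notin U_i$, this extension is nonzero on some other end $M_j$. By Proposition~\ref{prop:two}, it vanishes on all the remaining ends, its restriction $\tilde\chi_j$ is regular, and $\sigma(M_j,\tilde\chi_j)=-\sigma(M_i,\chi)$. Hence $x\in V_{ij}$ and $\phi_{ij}(x)=\tilde\chi_j+U_j$. This element is nonzero because $x$ is. We have shown that for each $(x,s)\in\Sigma(M_i,U_i)$ there is an index $j\ne i$ with
\begin{equation}\label{eq:partner}
x\in V_{ij}\qquad\text{and}\qquad(\phi_{ij}x,-s)\in\Sigma(M_j,U_j).
\end{equation}

\emph{Step 3: the marked elements generate.} By Corollary~\ref{cor:regular}(2), the regular characters of $W$ generate $V(W)$. So their images generate $V_i$. Suppose that a regular $\tilde\chi\in V(W)$ has nonzero image in $V_i$. Then $\tilde\chi_i\notin U_i$, so $\tilde\chi$ is nonzero on a second end. By Proposition~\ref{prop:two}(2), $\tilde\chi_i$ is regular, so its image in $V_i$ is marked. Thus $X(M_i,U_i)$ is a marked form.

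\emph{Step 4: conclusion.} By Steps 2 and 3, $V_i=\sum_{j\ne i}V_{ij}$. The summands are mutually orthogonal and $\lambda$ is nonsingular, so the sum is direct. By Step 2 it is a decomposition of $X(M_i,U_i)$.

In particular, the index $j$ in \eqref{eq:partner} is the unique one with $x\in V_{ij}$. So $\phi_{ij}$ carries marks to their negatives, and so does its inverse $\phi_{ji}$. Hence $X_{ji}\cong-X_{ij}$.
\end{proof}

\subsection{The homomorphism}\label{sec:psi}

The kernels depend on the filling. We remove this dependence by making them as large as possible.

\begin{definition}
A subgroup $U\subseteq V(M)$ is \emph{realizable} if it is the kernel at $M$ of a cobordism from $M$ to some rational homology sphere. It is \emph{maximal} if it is realizable and no larger subgroup containing it is realizable.
\end{definition}

The product cobordism realizes $U=0$, so maximal subgroups exist. The kernel of any filling at any end is realizable. This follows from (F3) if $n\ge2$, and by deleting a ball if $n=1$. The manifolds $M$ and $-M$ have the same realizable subgroups, and $X(-M,U)=-X(M,U)$.

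\begin{theorem}\label{thm:psi}
For maximal $U\subseteq V(M)$, the class
\[
\Psi_p(M)=[X(M,U)]\in\F_p
\]
does not depend on $U$. It defines a homomorphism $\Psi_p\colon\Th\to\F_p$.
\end{theorem}

\begin{proof}
Let $W$ be a filling of $M_1,\dots,M_n$, and let $U_i'\subseteq V(M_i)$ be any maximal subgroups. We claim that
\begin{equation}\label{eq:sum}
\sum_i[X(M_i,U'_i)]=0 .
\end{equation}
Let $E_i$ be a cobordism from $M_i$ to $N_i$ that realizes $U_i'$. Glue the doubled cobordism $E_i\cup_{N_i}-E_i$ to the end $M_i$ of $W$, leaving free the copy of $M_i$ in $E_i$. Doing this for every $i$ gives a new filling $W'$ of $M_1,\dots,M_n$, by (F1).

A character in $U_i'$ has an extension over $E_i$ that vanishes on $N_i$. Extending this by zero shows that the kernel of $W'$ at $M_i$ contains $U_i'$. That kernel is realizable, so it equals $U_i'$ by maximality. Theorem~\ref{thm:match}, applied to $W'$, now gives \eqref{eq:sum}.

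Apply \eqref{eq:sum} to $M\times[0,1]$, with arbitrary maximal subgroups at the two ends. This shows that $\Psi_p(M)$ is well defined. Applying it to a cobordism shows that $\Psi_p$ is a cobordism invariant. Applying it to the filling in (F2) shows that $\Psi_p$ is additive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
We have $\Psi_p(M)=0$ unless $p$ divides $|H_1(M)|$. So the maps $\Psi_p$ combine to a homomorphism
\[
\Psi\colon\Th\longrightarrow\F=\bigoplus_p\F_p .
\]
Forgetting the marks defines a homomorphism $\F\to W(\Q/\Z)$. The form on $U^\perp/U$ is Witt equivalent to the form on $V(M)$, and the linking form is the orthogonal sum of its primary parts. So the composite is $\lk$.

If $M$ has finite order, then so does $\Psi(M)$. Every torsion element of $\F$ is killed by $2$. Hence $2\lk(M)=0$.
\end{proof}

\section{Applications and computations}\label{sec:apps}

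We compute $\Psi$ for three families of manifolds. The first two give Theorem~\ref{thm:main}.

\subsection{The lens spaces $L(m,1)$}

Regard $L(m,1)$ as integral surgery on the unknot, with meridian $\mu$. For $0<r<m$, let $\chi_r(\mu)=r/m$. Then $\theta(\chi_r)=\pm r^2/m$. By \cite[Lemma 3.1]{CG78}, for one of the two orientations, which we now fix,
\begin{equation}\label{eq:lens}
\sigma(L(m,1),\chi_r)=\frac{2r(m-r)}{m}-1 .
\end{equation}

\begin{proposition}\label{prop:lens}
Let $S$ be the set of integers $m\ge3$ with $m\ne4$. There are homomorphisms $\psi_m\colon\Th\to\Z$, for $m\in S$, such that $\psi_m(L(m,1))=1$ and $\psi_m(L(m',1))=0$ for all other $m'\in S$. On any given element of $\Th$, all but finitely many $\psi_m$ vanish.
\end{proposition}

\begin{proof}
Let $m\in S$ and let $p$ divide $m$. Suppose that a nonzero character $\chi_r$ lies in a realizable subgroup. It is regular by Example~\ref{ex:regular}. Lemma~\ref{lem:kernel} and \eqref{eq:lens} give $r(m-r)=m$. This forces $(m,r)=(4,2)$, which is excluded.

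Thus $0$ is the only realizable subgroup, and $\Psi_p(L(m,1))=[T_{m,p}]$, where $T_{m,p}=X(L(m,1),0)$. This marked form is cyclic and nonzero, so it is indecomposable.

By \eqref{eq:lens}, all marks of $T_{m,p}$ are at least $(m-2)/m>0$. Hence $T_{m,p}$ is not isomorphic to any $-T_{m',p}$, and it generates a $\Z$ summand of $\F_p$. The least mark on an element of order $p$ is $2m(p-1)/p^2-1$, which determines $m$. So the forms $T_{m,p}$ are pairwise non-isomorphic.

For each $m\in S$ choose a prime $p$ dividing $m$, and let $\psi_m$ be the coefficient of $[T_{m,p}]$ in $\Psi$.
\end{proof}

\subsection{Elements of order two}

The examples are modeled on the double branched covers in \cite{Liv}. Write $\sigma_J$ for the Levine--Tristram signature function of a knot $J$. We need the usual satellite formula, and we include its proof.

\begin{lemma}\label{lem:sat}
Let $N'$ be obtained from $N$ by replacing a tubular neighborhood of a knot $\gamma$ with the exterior of $J$. The meridian of $J$ is glued to a longitude of $\gamma$, and the longitude of $J$ to the meridian of $\gamma$. Identify $H_1(N')$ with $H_1(N)$. If $\chi(\gamma)\ne0$, then
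\[
\sigma(N',\chi)=\sigma(N,\chi)\pm\sigma_J\bigl(e(\chi(\gamma))\bigr),
\]
where the sign depends only on conventions.
\end{lemma}

\begin{proof}
Let $Y$ be the zero surgery on $J$, with the character that sends the meridian to $\chi(\gamma)$. Its signature defect is $\pm\sigma_J(e(\chi(\gamma)))$, by \cite[Lemma 3.1]{CG78}.

Glue $N\times[0,1]$ to $Y\times[0,1]$ by identifying the neighborhood of $\gamma$ with the surgery solid torus. The result $X$ is a bordism from $N\sqcup Y$ to $N'$, and the characters extend over it. The solid torus has no twisted homology, and its untwisted first homology injects into that of $Y$. By the Mayer--Vietoris sequence, the second homology of $X$ comes from its boundary in both cases. So $\sign_\chi X=\sign X=0$.
\end{proof}

For $k\ge0$, let $J_k$ be the connected sum of $k$ copies of the $(2,5)$ torus knot. Tie $J_k$ into one component of the Hopf link and its mirror image into the other. Let $N_k$ be the result of surgery on this link, with framings $2$ and $-2$.

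As an unoriented framed link, this link is isotopic to its mirror image, with the components exchanged. So $N_k\cong-N_k$. The linking matrix is $\left(\begin{smallmatrix}2&1\\1&-2\end{smallmatrix}\right)$ for every $k$. Hence all the $N_k$ have the same linking form, and $H_1(N_k)=\Z/5$, with meridians satisfying $\mu_2=-2\mu_1$.

\begin{proposition}\label{prop:torsion}
We have $\Psi(N_k)=[Y_k]$, where $Y_k$ is indecomposable and $Y_k\cong-Y_k$. The forms $Y_k$ fall into infinitely many isomorphism classes.
\end{proposition}

\begin{proof}
Only $p=5$ contributes. The obstruction $\theta$ is nonzero on every nonzero character, so by Lemma~\ref{lem:lag} the only realizable subgroup is $0$. Put $Y_k=X(N_k,0)$. It is cyclic of order $5$, and $Y_k\cong-Y_k$ because $N_k\cong-N_k$.

Let $\chi(\mu_1)=1/5$. This character is the only extension of its restriction to the circle $\mu_1$, so it is regular by Corollary~\ref{cor:regular}(1). The signature of the $(2,5)$ torus knot is $-2$ at $e(1/5)$ and $-4$ at $e(\pm2/5)$. Applying Lemma~\ref{lem:sat} along $\mu_1$ and $\mu_2$ gives
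\[
\sigma(N_k,\chi)=\sigma(N_0,\chi)\pm2k .
\]
So the marks of $Y_k$ are unbounded as $k$ grows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose an infinite set $I$ of positive integers such that $Y_0$ and the $Y_k$, $k\in I$, are pairwise non-isomorphic. Let $\varphi_k\colon\Th\to\Z/2$ be the coefficient of $[Y_k]$ in $\Psi$.

The linking form of $L(n^2,1)$ is metabolic. The manifold $N_k\#N_0$ has order at most two in $\Th$, and $\lk(N_k\#N_0)=2\lk(N_0)=0$. These manifolds therefore define a homomorphism
\[
\iota\colon\bigoplus_{n\ge3}\Z\ \oplus\ \bigoplus_{k\in I}\Z/2\longrightarrow\ker(\lk)\subseteq\Th .
\]

The maps $\psi_{n^2}$ and $\varphi_k$ together define a homomorphism from $\Th$ back to this direct sum. Each $\psi_{n^2}$ vanishes on torsion elements. Each $\varphi_k$ vanishes on every $L(n^2,1)$, since no $T_{m,p}$ is isomorphic to its negative. By Propositions~\ref{prop:lens} and~\ref{prop:torsion}, the homomorphism is a left inverse of $\iota$.
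\end{proof}

\subsection{Lens spaces of prime order}

We use the following rigidity theorem of Atiyah and Bott \cite[\S7]{AB}; for its expression in terms of characters, see \cite{APS}. Let $L$ and $L'$ be oriented $3$-dimensional lens spaces whose fundamental groups have the same prime order $p$. If some isomorphism $V(L)\to V(L')$ preserves $\sigma$, then there is an orientation-preserving diffeomorphism from $L$ to $L'$.

\begin{theorem}\label{thm:prime}
Let $L_1,\dots,L_n$ be lens spaces whose fundamental groups have prime order. Then $L_1\#\cdots\#L_n$ bounds a topological rational homology ball if and only if the summands can be divided into pairs of the form $L,-L$. In particular, it bounds a topological rational ball exactly when it bounds a smooth one.
\end{theorem}

\begin{proof}
The manifold $L\#-L$ bounds a smooth rational ball, so the condition is sufficient.

Conversely, let $L$ have prime order $p$. The obstruction $\theta$ is nonzero on every nonzero element of $V(L)$. So the only realizable subgroup is $0$, and $\Psi(L)=[X(L,0)]$. This marked form is indecomposable. It records $\sigma(L,\chi)$ for every nonzero $\chi$, so it determines the oriented manifold $L$.

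A sum of classes of indecomposable forms vanishes in $\F$ only if the terms can be divided into pairs $T,-T$. The theorem follows.
\end{proof}

\begin{example}
The linking form of the sum of four copies of $L(3,1)$ is metabolic. By Theorem~\ref{thm:prime}, this manifold bounds no topological rational ball. One can see this without signatures.

A ball would give, by (F1) and (F2), a filling of four copies of $L(3,1)$. Since $P=P^\perp$, the group $P\subseteq(\Z/3)^4$ would have order $9$. Each of its elements would satisfy $x_1^2+x_2^2+x_3^2+x_4^2=0$ in $\Z/3$, so each nonzero element would have exactly three nonzero coordinates. But by Corollary~\ref{cor:regular}(2) and Proposition~\ref{prop:two}, $P$ is generated by elements with at most two nonzero coordinates.
\end{example}

\end{document}
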